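\documentclass{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{cite}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\cinf}{C^\infty}
\newcommand{\ccinf}{C_c^\infty}
\newcommand{\supp}{\mathop{\mathrm{supp}}}
\newcommand{\WF}{\mathop{\mathrm{WF}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HS}{\mathrm{HS}}

\title{Multi-wave imaging in unknown attenuating media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study thermoacoustic tomography in the damped wave model when the sound speed, the attenuation and the source are all unknown.
For almost every source, one boundary measurement of finite duration determines all three, provided the speed is non-trapping and the attenuation is not constant on any open set.
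No simplicity, foliation, monotonicity or smallness condition is needed, and the competing medium is arbitrary.
The same measurement determines an anisotropic medium up to isometry.
For generic attenuation we also treat partial boundary data and trapping speeds.
Explicit examples in three dimensions show that uniqueness fails for some sources.
\end{abstract}

\section{Introduction}

In thermoacoustic and photoacoustic tomography, a short electromagnetic pulse heats tissue, and the ultrasound produced by its expansion is recorded on a surrounding surface.
The first step in forming an image is to find the initial pressure from this recording.
That step requires the sound speed and the attenuation of the tissue, and in practice neither is known.

For a known medium the theory is well developed.
Stefanov and Uhlmann \cite{SU09} proved uniqueness and stability for a variable speed and gave a Neumann series for the source.
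Homan \cite{Homan} carried these results over to the damped wave equation, with convergence of the series for small attenuation.
Large attenuation, partial data and memory terms were treated later \cite{Pal16, Pal22, AP}.

Much less is known when the medium must be found from the same recording.
Even without attenuation, the linearized problem for the speed and the source is unstable \cite{SU13}.
Uniqueness has been proved for radial speeds \cite{FH}, under harmonicity or monotonicity conditions \cite{LU, KM, KU}, for piecewise constant or partly separated configurations \cite{KL, CJLLT}, and when the source is a prescribed function of the speed \cite{Mor}.
Generic results for one passive measurement appear in \cite{FK}, where a potential is recovered on a known closed manifold.
A wave speed can also be recovered from a family of point sources \cite{ISTU}, or from a white noise input observed for all time \cite{HLO, HLOS}.
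We know of no earlier result that recovers speed, attenuation and source together in the damped model.

We use the model of \cite{Homan}.
Let $\Omega \subset \R^n$, $n \ge 2$, be a bounded domain whose boundary $\Gamma$ is smooth and has positive definite second fundamental form.
The pressure solves
\begin{equation}
 \label{Model}
 \left\{
 \begin{array}{rcl}
  (\partial_t^2 + a\partial_t + A) u & = & 0 \text{\ in\ } (0, \infty) \times \R^n, \\
  u|_{t=0} & = & f, \\
  \partial_t u|_{t=0} & = & -af.
 \end{array}
 \right.
\end{equation}
In the \emph{isotropic} model $A = -c^2\Delta$, and we put $g = c^{-2}\,dx^2$.
In the \emph{anisotropic} model $A = -\Delta_g$ for a Riemannian metric $g$.
A \emph{medium} is a pair $(g, a)$, smooth on $\R^n$, with $a \ge 0$, such that $g$ is Euclidean and $a = 0$ outside $\Omega$.
The source $f$ is a real function in $H_D(\Omega) = H^1_0(\Omega)$, extended by zero.
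The measurement is the trace of $u$ on $(0, T) \times \Gamma^\prime$, where $0 < T \le \infty$ and $\Gamma^\prime \subset \Gamma$ is open and nonempty.
The data are complete if $\Gamma^\prime = \Gamma$.

Our goal is to recover the triple $(g, a, f)$.
The main result, Theorem \ref{Complete-Uniqueness}, says that complete data do this whenever $T$ exceeds the length of the longest geodesic in $\Omega$, the attenuation is not constant on any open subset of $\Omega$, and $f$ has no microlocal symmetry.
The last condition does not involve the medium.
It holds almost surely after an arbitrarily small Gaussian perturbation of any given source.
Some condition on $f$ is necessary, by Theorem \ref{Non-Uniqueness}.

The attenuation is what makes the proof work.
Each singularity of $f$ splits in two, and the halves leave $\Omega$ through opposite ends of a geodesic.
The ratio of their amplitudes does not depend on $f$, and measures the difference between the attenuations met on the two legs.
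Moving the starting point along the geodesic, we obtain the value of $a$ at every travel time.
This comparison of the two directions along a ray also underlies the identification problem for the attenuated X-ray transform \cite{Stef}.
We then show that a conjugacy of geodesic flows which preserves such a function comes from an isometry.
Travel times alone would leave us with the lens rigidity problem, whose known solutions need further hypotheses, such as a convex foliation \cite{SUV} or analyticity \cite{Vargo}.
Here no lens rigidity theorem is used.
We prove no stability estimate, and the method gives nothing beyond lens data when $a \equiv 0$.

In the second section, we extract the lens data and the attenuation along geodesics from the measurement.
The third section contains the uniqueness theorem for complete data and the counterexamples.
In the fourth section, we consider partial data and trapping speeds.
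The last section shows that almost every source satisfies our condition.

\section{Singularities of the measured wave}

We first fix notation for geodesics.

{\bf Notation.}
Let $p(x, \xi) = |\xi|_g$, let $\Phi^t$ be its Hamilton flow on $T^*\R^n \setminus 0$, and let $\pi$ be the projection to $\R^n$.
The flow commutes with multiplication of covectors by positive numbers.
Let $\partial_-$ be the set of unit covectors over $\Gamma$ that point strictly into $\Omega$.
It is connected, and it is the same for all media.
For $\sigma \in \partial_-$, let $\ell(\sigma) \in (0, \infty]$ be the first positive time at which $\pi\Phi^t\sigma \in \Gamma$.
We call the geodesic up to that time the \emph{chord} of $\sigma$.
It is \emph{observed} if $\ell(\sigma) < T$ and both of its ends lie in $\Gamma^\prime$.
Finally, $T_0(g)$ is the supremum of the lengths of geodesics in $\Omega$.

The metric is Euclidean to infinite order at $\Gamma$, so $\Gamma$ is strictly convex for $g$.
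Thus a geodesic can leave $\Omega$ only transversally, and it never returns.
It follows that $\ell : \partial_- \to (0, \infty]$ is continuous.
Also, $\ell(\sigma) \to 0$ as $\sigma$ approaches a covector tangent to $\Gamma$.

Our condition on the source is the following.
A \emph{graph operator} at $\rho \in T^*\R^n \setminus 0$ is a classical Fourier integral operator $E$ of order zero, with compactly supported kernel, associated with the graph of a homogeneous canonical transformation $F$ between open conic sets, the second of which contains $\rho$.

\begin{definition}
A source $f$ is \emph{asymmetric} if the following holds for every $\rho \in T^*\Omega \setminus 0$ and every graph operator $E$ at $\rho$.
If $\rho \notin \WF(Ef - f)$, then near $\rho$ the map $F^{-1}$ is the identity and the principal symbol of $E$ is one.
\end{definition}

In words, no part of $f$ is a microlocal copy of another part, or a nontrivial multiple of itself.
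Almost every source has this property, in the following sense.
The proof is postponed to the last section.

\begin{prop}
\label{Random-Sources}
Let $s > n/2 + 1$, and let $\chi \in \cinf(\R^n)$ be positive in $\Omega$ and zero elsewhere.
Let $W$ be real Gaussian white noise on $\R^n$.
For every $f_0 \in H_D(\Omega)$, the source
\[
 f = f_0 + \chi (1 - \Delta)^{-s/2} W
\]
almost surely belongs to $H_D(\Omega)$ and is asymmetric.
\end{prop}

The random term can be made as small as we like, and of any prescribed finite smoothness, by the choice of $\chi$ and $s$.
The exceptional event does not depend on any medium.

We use the standard calculus of Fourier integral operators and Egorov's theorem \cite{Hor, Taylor}.
On a bounded time interval, finite speed of propagation allows us to replace $\R^n$ by a flat torus of large side, and we do so in Lemma \ref{Parametrix} and Proposition \ref{Chords}.
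The operator $A$ is self-adjoint on $L^2(\mu\,dx)$, where $\mu = c^{-2}$ in the isotropic model and $\mu = (\det g)^{1/2}$ in the anisotropic one.
In both cases $\mu = 1$ outside $\Omega$.
Set
\[
 Q = (1 + \mu^{1/2} A \mu^{-1/2})^{1/2}.
\]
This is a classical pseudodifferential operator with principal symbol $p$, self-adjoint on $L^2(dx)$.
The next lemma is a form of the parametrix in \cite{Homan}.

\begin{lemma}
\label{Parametrix}
There are smooth families $B_\pm(t)$ of elliptic pseudodifferential operators of order zero such that, modulo a smooth function of $(t, x)$,
\[
 \mu^{1/2} u = e^{-itQ} B_+(t) f + e^{itQ} B_-(t) f.
\]
Their principal symbols are
\begin{equation}
 \label{Amplitudes}
 b_\pm(t, \rho) = \frac{1}{2}\, \mu(\pi\rho)^{1/2} \exp\left( -\frac{1}{2} \int_0^t a(\pi\Phi^{\pm r}\rho)\, dr \right).
\end{equation}
\end{lemma}

\begin{proof}
The function $\mu^{1/2}u$ is annihilated by $\partial_t^2 + a\partial_t + Q^2 - 1$.
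Applying this operator to $e^{\mp itQ}B_\pm(t)$, we see that we need, modulo smoothing operators,
\[
 \mp 2iQB_\pm^\prime + B_\pm^{\prime\prime} - B_\pm + a_\pm(t)(\mp iQB_\pm + B_\pm^\prime) = 0,
 \qquad a_\pm(t) = e^{\pm itQ} a\, e^{\mp itQ}.
\]
By Egorov's theorem, $a_\pm(t)$ has principal symbol $a \circ \pi \circ \Phi^{\pm t}$.
The leading equation is therefore $2\partial_t b_\pm + (a \circ \pi \circ \Phi^{\pm t}) b_\pm = 0$.
The Cauchy data require, at $t = 0$,
\[
 B_+ + B_- = \mu^{1/2}, \qquad -iQ(B_+ - B_-) + B_+^\prime + B_-^\prime = -a\mu^{1/2}.
\]
Hence $b_\pm(0) = \mu^{1/2}/2$, which gives \eqref{Amplitudes}.
Each lower order term satisfies the same ordinary differential equation with a known right side and known initial value.
Asymptotic summation and well-posedness of the Cauchy problem finish the construction.
\end{proof}

For the rest of this section, $(g_j, a_j, f_j)$, $j = 1, 2$, are two triples in the same model, with solutions $u_j$ such that
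\begin{equation}
 \label{Same-Data}
 u_1 = u_2 \quad \text{on\ } (0, T) \times \Gamma^\prime.
\end{equation}
Objects belonging to the two media carry the index $j$.

\begin{lemma}
\label{Exterior}
Let $v = u_1 - u_2$.
A null bicharacteristic that leaves $\Gamma^\prime$ transversally into $\R^n \setminus \overline{\Omega}$, at a time in $(0, T)$, does not meet $\WF(v)$ at any later time.
If $\Gamma^\prime = \Gamma$, then $v = 0$ on $(0, T) \times (\R^n \setminus \overline{\Omega})$.
\end{lemma}

\begin{proof}
In the exterior, $v$ is a finite energy solution of the free wave equation with zero Cauchy data.
The second statement follows from uniqueness for the exterior Dirichlet problem.

For the first, consider the incoming exterior bicharacteristic that reflects into the given one.
By convexity, it stays outside $\overline{\Omega}$ when followed back to $t = 0$.
For small times $v$ vanishes near it, so it carries no singularity of $v$.
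Near the point of reflection $v$ has zero Dirichlet data.
At such a hyperbolic point, regularity passes from the incoming bicharacteristic to the outgoing one \cite[Section 24.2]{Hor}.
It then propagates along the outgoing one for all time.
\end{proof}

The next proposition is the main analytic step.
The source is assumed asymmetric in the first medium, while the chord is assumed observed in the second.

\begin{prop}
\label{Chords}
Assume \eqref{Same-Data}, with $f_1$ asymmetric.
If the $g_2$-chord of $\sigma \in \partial_-$ is observed, then
\begin{equation}
 \label{Lens}
 \ell_1(\sigma) = \ell_2(\sigma), \qquad \Phi_1^{\ell_1(\sigma)}\sigma = \Phi_2^{\ell_2(\sigma)}\sigma,
\end{equation}
and
\begin{equation}
 \label{Marker}
 a_1(\pi\Phi_1^s\sigma) = a_2(\pi\Phi_2^s\sigma) \quad \text{for all\ } s \in \R.
\end{equation}
\end{prop}

\begin{proof}
Write $\ell = \ell_2(\sigma)$ and fix $0 < s < \min(\ell_1(\sigma), \ell)$.
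Put
\[
 \rho_j = \Phi_j^s\sigma, \qquad t_- = s + 1, \qquad t_+ = \ell - s + 1.
\]
The covectors $\eta_\pm = \Phi_2^{\pm t_\pm}\rho_2$ lie over the exterior.
Since the two flows agree there, also $\eta_- = \Phi_1^{-t_-}\rho_1$.

By Lemma \ref{Parametrix}, in the exterior $v = v_+ + v_-$ modulo a smooth function, where
\[
 v_\pm(t) = e^{\mp itQ_1}B_{\pm,1}(t) f_1 - e^{\mp itQ_2}B_{\pm,2}(t) f_2.
\]
Over the exterior, $\WF(v_\pm) \subset \{\tau = \mp|\xi|\}$, and these two sets are disjoint.
The bicharacteristic in $\{\tau = \mp|\xi|\}$ that passes through $\eta_\pm$ at time $t_\pm$ left $\Gamma^\prime$ at time $t_\pm - 1 \in (0, T)$.
By Lemma \ref{Exterior}, it carries no singularity of $v$ in the exterior, and hence none of $v_\pm$.
Restricting to a time slice, we obtain
\begin{equation}
 \label{Slices}
 \eta_\pm \notin \WF(v_\pm(t_\pm)).
\end{equation}

From now on $B_{\pm,j}$ means $B_{\pm,j}(t_\pm)$, and inverses are parametrices.
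Define
\[
 V_\pm = e^{\pm it_\pm Q_2} e^{\mp it_\pm Q_1}, \qquad K_\pm = B_{\pm,2}^{-1} V_\pm B_{\pm,1}.
\]
The operator $V_\pm$ is unitary, with canonical transformation $\Phi_2^{\mp t_\pm}\Phi_1^{\pm t_\pm}$.
By \eqref{Slices}, both $K_+f_1 - f_2$ and $K_-f_1 - f_2$ are microlocally smooth at $\rho_2$.
Subtraction eliminates $f_2$.
As the canonical transformation of $K_-$ takes $\rho_1$ to $\rho_2$, we find
\[
 \rho_1 \notin \WF(Ef_1 - f_1), \qquad E = K_-^{-1}K_+.
\]
After cutting off its kernel, $E$ is a graph operator at $\rho_1$, with
\[
 F = \Phi_1^{t_-}\, \Phi_2^{-t_- - t_+}\, \Phi_1^{t_+}.
\]

Since $f_1$ is asymmetric, $F$ is the identity near $\rho_1$.
The equation $F\rho_1 = \rho_1$ reads $\Phi_1^{\ell+1}\sigma = \Phi_2^{\ell+1}\sigma$.
Going back one unit of time along the exterior line gives $\Phi_1^{\ell}\sigma = \Phi_2^{\ell}\sigma$, which is an outward covector over $\Gamma$.
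This proves \eqref{Lens}.
In particular, $s$ may be any number in $(0, \ell)$.

Asymmetry also says that the principal symbol of $E$ is one at $\rho_1$.
We have
\[
 E = B_{-,1}^{-1} \left( V_-^* B_{-,2} B_{+,2}^{-1} V_- \right) \left( V_-^* V_+ \right) B_{+,1}.
\]
Near $\rho_1$, the unitary operator $V_-^*V_+$ is pseudodifferential, so its principal symbol has modulus one.
Egorov's theorem, applied to the first bracket, now gives
\[
 \frac{b_{+,1}(t_+, \rho_1)}{b_{-,1}(t_-, \rho_1)} = \frac{b_{+,2}(t_+, \rho_2)}{b_{-,2}(t_-, \rho_2)}.
\]
Let $\delta(r) = a_1(\pi\Phi_1^r\sigma) - a_2(\pi\Phi_2^r\sigma)$, which vanishes for $r \notin (0, \ell)$.
By \eqref{Amplitudes}, the last identity is
\[
 \int_s^\ell \delta(r)\, dr = \int_0^s \delta(r)\, dr, \qquad 0 < s < \ell.
\]
Differentiating in $s$ gives $\delta = 0$.
\end{proof}

We have no prior knowledge of which $g_2$-chords are observed.
A continuity argument removes this difficulty.
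Let $\mathcal{G} \subset \partial_-$ be the open set of covectors whose $g_1$-chord is observed.
Let $\mathcal{G}_0$ be the union of those components of $\mathcal{G}$ whose closure contains a covector tangent to $\Gamma$ at a point of $\Gamma^\prime$.

\begin{lemma}
\label{Continuity}
Assume \eqref{Same-Data}, with $f_1$ asymmetric.
Then \eqref{Lens} and \eqref{Marker} hold for every $\sigma \in \mathcal{G}_0$.
\end{lemma}

\begin{proof}
Let $\mathcal{B}$ be the set of $\sigma \in \mathcal{G}$ whose $g_2$-chord is observed.
It is open.
By Proposition \ref{Chords}, \eqref{Lens} holds on $\mathcal{B}$.
By continuity, \eqref{Lens} then holds on the closure of $\mathcal{B}$ in $\mathcal{G}$, so $\mathcal{B}$ is closed in $\mathcal{G}$.
Near a covector tangent to $\Gamma$ at a point of $\Gamma^\prime$, the chords of both metrics are short, and hence observed.
Thus $\mathcal{B}$ meets every component of $\mathcal{G}_0$, and so contains $\mathcal{G}_0$.
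Now apply Proposition \ref{Chords}.
\end{proof}

\section{Complete data}

In this section $\Gamma^\prime = \Gamma$.

\subsection{Uniqueness}

\begin{theorem}
\label{Complete-Uniqueness}
Assume that $T_0(g_1) < T \le \infty$, that $a_1$ is not constant on any nonempty open subset of $\Omega$, and that $f_1$ is asymmetric.
Let $(g_2, a_2, f_2)$ be any triple in the same model with $u_1 = u_2$ on $(0, T) \times \Gamma$.
Then:
\begin{enumerate}
\item In the isotropic model, $c_1 = c_2$, $a_1 = a_2$ and $f_1 = f_2$.
\item In the anisotropic model, there is a diffeomorphism $\psi$ of $\R^n$, equal to the identity outside $\Omega$, such that
\[
 g_1 = \psi^*g_2, \qquad a_1 = a_2 \circ \psi, \qquad f_1 = f_2 \circ \psi.
\]
\end{enumerate}
\end{theorem}

The second metric may be trapping, and $f_2$ is an arbitrary element of $H_D(\Omega)$.
The diffeomorphism in the second part cannot be avoided, since it does not change the data.
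By Proposition \ref{Random-Sources}, a randomly perturbed source almost surely satisfies the conclusion for all pairs of media as above at once.

We prove the theorem with the help of two lemmas.
The first takes the place of lens rigidity.

\begin{lemma}
\label{Fibers}
Let $\kappa$ be a smooth homogeneous canonical map of $T^*\R^n \setminus 0$ into itself such that $a_1 \circ \pi = a_2 \circ \pi \circ \kappa$.
If $da_1(x) \ne 0$, then $\pi \circ \kappa$ is constant on $T_x^*\R^n \setminus 0$.
\end{lemma}

\begin{proof}
The integral curves of the Hamilton field of $a_j \circ \pi$ are the vertical lines $r \mapsto (x, \xi - r\,da_j(x))$.
Being canonical, $\kappa$ sends the curves for $j = 1$ to curves for $j = 2$.
Write $y = \pi \circ \kappa$.
If $\xi$ is not a multiple of $da_1(x)$, the line through $\xi$ avoids zero, and
\[
 y(x, \xi) = y(x, \xi + r\,da_1(x)) = y(x, r^{-1}\xi + da_1(x)), \qquad r > 0,
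\]
because $y$ is homogeneous of degree zero.
Letting $r \to \infty$ gives $y(x, \xi) = y(x, da_1(x))$.
Since $n \ge 2$, such $\xi$ are dense in the fiber.
\end{proof}

The second lemma is Homan's uniqueness theorem \cite[Theorem 2]{Homan}.
We include the short argument, so as to cover the anisotropic model.

\begin{lemma}
\label{Source}
Suppose $T > 2\sup_{x \in \Omega} d_g(x, \Gamma)$.
If the solution of \eqref{Model} vanishes on $(0, T) \times (\R^n \setminus \overline{\Omega})$, then $f = 0$.
\end{lemma}

\begin{proof}
We may assume $T < \infty$.
The coefficients are smooth and independent of $t$, so Tataru's theorem applies \cite{Tataru}.
In its global form, it says that a solution vanishing on $(0, T) \times U$, with $U$ open, vanishes wherever $d_g(x, U) < T/2 - |t - T/2|$.
Take $U = \R^n \setminus \overline{\Omega}$.
Then $u = 0$ for all $t$ near $T/2$, and uniqueness for the backward Cauchy problem gives $f = 0$.
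\end{proof}

\begin{proof}[Proof of Theorem \ref{Complete-Uniqueness}]
Every $g_1$-chord is observed, so $\mathcal{G}_0 = \partial_-$.
By Lemma \ref{Continuity}, \eqref{Lens} and \eqref{Marker} hold for all $\sigma$.
We form the usual conjugacy associated with equal lens data,
\[
 \kappa(\rho) = \Phi_2^t\Phi_1^{-t}\rho, \qquad t \text{\ large}.
\]
Since $g_1$ is non-trapping, the right side is independent of $t$ for large $t$, locally uniformly in $\rho$.
So $\kappa$ is a smooth homogeneous canonical map on $T^*\R^n \setminus 0$, and $p_1 = p_2 \circ \kappa$.
It satisfies $\kappa(\Phi_1^s\sigma) = \Phi_2^s\sigma$ for $\sigma \in \partial_-$.
By \eqref{Lens}, it is the identity over $\R^n \setminus \Omega$.
By \eqref{Marker}, $a_1 \circ \pi = a_2 \circ \pi \circ \kappa$ everywhere.

The set where $da_1 \ne 0$ is dense in $\Omega$.
Lemma \ref{Fibers} and continuity show that $\pi \circ \kappa = \psi \circ \pi$ for a smooth map $\psi : \R^n \to \R^n$, equal to the identity outside $\Omega$.
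A homogeneous canonical map preserves the one-form $\xi \cdot dx$.
Hence, if $\kappa(x, \xi) = (\psi(x), \eta)$, then $\xi = d\psi(x)^T\eta$.
This shows that $d\psi$ is invertible and that $\kappa$ is the cotangent lift of $\psi$.
The identity $p_1 = p_2 \circ \kappa$ becomes $g_1 = \psi^*g_2$, and we also have $a_1 = a_2 \circ \psi$.

A local isometry from a complete manifold is a covering map, so $\psi$ is a diffeomorphism of $\R^n$.
In the isotropic model $\psi$ is conformal for the Euclidean metric.
Conformal maps are real analytic, by Liouville's theorem if $n \ge 3$ and by the Cauchy--Riemann equations if $n = 2$.
In that model $\psi$ is therefore the identity.

In either model, $u_1(t, x) - u_2(t, \psi(x))$ solves \eqref{Model} in the first medium, with source $f_1 - f_2 \circ \psi$.
By Lemma \ref{Exterior}, it vanishes in the exterior for $0 < t < T$.
The two legs of any chord through $x$ each have length at least $d_{g_1}(x, \Gamma)$, so $2d_{g_1}(x, \Gamma) \le T_0(g_1)$.
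Lemma \ref{Source} now gives $f_1 = f_2 \circ \psi$.
\end{proof}

\begin{remark}
The hypothesis on $a_1$ was used only to identify the metric.
Without it, the data still determine the lens data, by \eqref{Lens}.
If $g_1 = g_2$ is known, or follows from a lens rigidity theorem, then \eqref{Marker} and Lemma \ref{Source} give $a_1 = a_2$ and $f_1 = f_2$ for arbitrary attenuations.
\end{remark}

\subsection{Non-uniqueness}

We now show that asymmetry cannot be replaced by $f_1 \ne 0$.
The examples use layers in which the attenuation exactly cancels the reflection caused by the speed.
Layers that are reflectionless from one side are familiar in optics; see for example \cite{HAL}.

\begin{theorem}
\label{Non-Uniqueness}
Let $\Omega$ be the unit ball in $\R^3$.
There are isotropic media $(c, a)$, arbitrarily close to $(1, 0)$ in $\cinf$, with $T_0 < \infty$ and with $a$ not constant on any open subset of $\Omega$, that have the following property.
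For every nonzero radial $f \in \ccinf(\{|x| < 1/2\})$, there is an infinite-dimensional family of triples $(\tilde{c}, \tilde{a}, \tilde{f})$ with
\[
 \tilde{c} \ne c, \qquad \tilde{a} \ne a, \qquad \tilde{f} \ne f,
\]
all of which produce the same data as $(c, a, f)$ on $(0, \infty) \times \Gamma$.
\end{theorem}

\begin{proof}
Write $r = |x|$.
Let $c(r) = 1 - \varepsilon e^{-1/(1 - r^2)}$ for $r < 1$, and $c = 1$ otherwise.
For small $\varepsilon > 0$ this speed is non-trapping.
Put $a = c^\prime$ for $r \ge 1/2$.
Extend $a$ to $r < 1/2$ as $\varepsilon$ times a fixed smooth positive radial function that is not constant on any open set.

The solution $u$ is smooth and radial, and $v = ru$ satisfies
\[
 v_{tt} + av_t = c^2v_{rr}.
\]
For $r > 1/2$, where $a = c^\prime$, the function $w = v_t + cv_r$ solves
\[
 w_t - cw_r + c^\prime w = 0.
\]
The characteristics of this equation move inward.
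Followed backward from a point with $r > 1/2$, they remain in $r > 1/2$, where $w|_{t=0} = 0$.
Hence
\begin{equation}
 \label{Outgoing}
 v_t + cv_r = 0 \quad \text{for\ } r \ge 1/2.
\end{equation}

Let $\theta$ be a smooth increasing diffeomorphism of $[0, \infty)$ with $\theta(r) = \lambda r$ for $r \le 1/2$, where $\lambda \ne 1$, and $\theta(r) = r$ for $r \ge 3/4$.
Define
\[
 \tilde{c}(\theta(r)) = \theta^\prime(r) c(r), \qquad
 \tilde{a}(\theta(r)) = a(r) + c(r)\frac{\theta^{\prime\prime}(r)}{\theta^\prime(r)}, \qquad
 \tilde{v}(t, \theta(r)) = v(t, r).
\]
Since $a > 0$ on $[1/2, 3/4]$, we have $\tilde{a} \ge 0$ whenever $\theta$ is close to the identity in $C^2$.
By the chain rule, at the point $(t, \theta(r))$,
\[
 \tilde{v}_{tt} + \tilde{a}\tilde{v}_t - \tilde{c}^2\tilde{v}_{rr}
 = (v_{tt} + av_t - c^2v_{rr}) + c\,\frac{\theta^{\prime\prime}}{\theta^\prime}\,(v_t + cv_r).
\]
The right side vanishes, by \eqref{Outgoing} for $r \ge 1/2$ and because $\theta^{\prime\prime} = 0$ for $r \le 1/2$.

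Set $\tilde{u}(t, x) = \tilde{v}(t, |x|)/|x|$.
For $|x| \le \lambda/2$ we have $\tilde{u}(t, x) = \lambda^{-1}u(t, x/\lambda)$, $\tilde{c}(x) = \lambda c(x/\lambda)$ and $\tilde{a}(x) = a(x/\lambda)$.
Thus all three are smooth, and $\tilde{u}$ solves \eqref{Model} in the new medium with source $\tilde{f}(x) = \lambda^{-1}f(x/\lambda)$.
Moreover, $\tilde{u} = u$ for $|x| \ge 3/4$.

Finally, $\tilde{c}(0) = \lambda c(0)$ and $\|\tilde{f}\|_{L^2}^2 = \lambda\|f\|_{L^2}^2$.
If $\tilde{a} = a$, then $a(\lambda r) = a(r)$ for small $r$, and $a$ would be constant near the origin.
So all three functions have changed.
Different $\theta$ give different $\tilde{c}$, because $\theta$ solves $\theta^\prime = \tilde{c}(\theta)/c$ with $\theta(0) = 0$.
\end{proof}

\section{Partial data}

The proof of Lemma \ref{Fibers} needs a whole curve of directions over each point.
With partial data, or in the presence of trapping, only a small open set of directions may be available.
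We make up for this with a generic condition on the attenuation.
Throughout this section the model is isotropic.

Given a medium, define functions on $\R^n$ by
\[
 h^{(1)} = a, \qquad h^{(k+1)} = c^2\, \nabla a \cdot \nabla h^{(k)}.
\]
We call $a$ \emph{nondegenerate} for $c$ if $dh^{(1)}, \dots, dh^{(n-1)}$ are linearly independent on a dense subset of $\Omega$.
For $n = 2$ this is the condition of Theorem \ref{Complete-Uniqueness}.
For $n = 3$ it says that $\nabla a$ and $\nabla(c^2|\nabla a|^2)$ are not parallel on any open set.

For every $c$, the nondegenerate attenuations form a residual set in the $\cinf$ topology.
Indeed, independence at a fixed $x \in \Omega$ is an open condition.
To see that it is dense, first arrange $a(x) > 0$ and $\nabla a(x) \ne 0$.
For $k \ge 2$, the covector $dh^{(k)}(x)$ equals $2D^ka(c^2\nabla a, \dots, c^2\nabla a, \cdot\,)$ plus terms involving fewer than $k$ derivatives of $a$.
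Small changes of $D^2a(x), \dots, D^{n-1}a(x)$, made in that order, therefore achieve independence.
It remains to intersect over a countable dense set of points.

\begin{theorem}
\label{Partial-Uniqueness}
Let $\Gamma^\prime$ and $T$ be arbitrary.
Assume that $a_1$ is nondegenerate for $c_1$, that $f_1$ is asymmetric, and that $u_1 = u_2$ on $(0, T) \times \Gamma^\prime$.
Then $c_1 = c_2$ and $a_1 = a_2$ on the union of the $g_1$-chords of all $\sigma \in \mathcal{G}_0$.
\end{theorem}

This union always contains the points of $\Omega$ near $\Gamma^\prime$.
For example, if $c_1 = 1$, $\Gamma^\prime$ is a cap on the unit sphere and $T > 2$, it contains the interior of the convex hull of $\Gamma^\prime$.
The theorem follows at once from Lemma \ref{Continuity} and the next lemma, applied with $\mathcal{O} = \mathcal{G}_0$.

\begin{lemma}
\label{Local-Rigidity}
Let $a_1$ be nondegenerate for $c_1$.
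If \eqref{Marker} holds for all $\sigma$ in an open set $\mathcal{O} \subset \partial_-$, then $c_1 = c_2$ and $a_1 = a_2$ on the $g_1$-chords of these $\sigma$.
\end{lemma}

\begin{proof}
On the open conic set
\[
 \mathcal{U} = \{ r\,\Phi_1^s\sigma : \sigma \in \mathcal{O},\ -\infty < s < \ell_1(\sigma),\ r > 0 \},
\]
define $\kappa(r\,\Phi_1^s\sigma) = r\,\Phi_2^s\sigma$.
Locally $\kappa = \Phi_2^t\Phi_1^{-t}$ for a fixed large $t$, so $\kappa$ is homogeneous and canonical.
It is the identity where $s < 0$.
We have $p_1 = p_2 \circ \kappa$ and $a_1 \circ \pi = a_2 \circ \pi \circ \kappa$.

For a function $h$ of $x$ alone, the double Poisson bracket $\{a, \{p^2/2, h\}\}$ equals $c^2\nabla a \cdot \nabla h$, up to a sign fixed by convention.
As $\kappa$ preserves brackets, induction gives
\[
 h_1^{(k)} \circ \pi = h_2^{(k)} \circ \pi \circ \kappa \quad \text{on\ } \mathcal{U}, \qquad k \ge 1.
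\]
Thus $d\kappa$ maps the Hamilton field of $h_1^{(k)} \circ \pi$ to a vertical vector.
By homogeneity, it also maps the radial field $\xi \cdot \partial_\xi$ to a vertical vector.
These fields span the vertical space at $(x, \xi)$ whenever $\xi, dh_1^{(1)}(x), \dots, dh_1^{(n-1)}(x)$ are independent.
This happens on a dense subset of the part of $\mathcal{U}$ over $\Omega$.
By continuity, $d(\pi \circ \kappa)$ annihilates vertical vectors throughout $\mathcal{U}$.

As in the proof of Theorem \ref{Complete-Uniqueness}, near each point of $\mathcal{U}$ the map $\kappa$ is now the cotangent lift of a local isometry from $g_1$ to $g_2$.
These local isometries are conformal, and hence real analytic.
Fix $\sigma \in \mathcal{O}$, and consider the set of $s < \ell_1(\sigma)$ such that $\kappa$ is the identity near $\Phi_1^s\sigma$.
It is open and contains the negative numbers.
By analyticity it is closed in $(-\infty, \ell_1(\sigma))$.
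So $\kappa$ is the identity on $\mathcal{U}$, where we therefore have $p_1 = p_2$ and $a_1 \circ \pi = a_2 \circ \pi$.
\end{proof}

\subsection{Trapping speeds}

If the whole boundary is observed for all time, no assumption on either speed is needed.

\begin{theorem}
\label{Trapping}
Assume that $a_1$ is nondegenerate for $c_1$ and that $f_1$ is asymmetric.
If $u_1 = u_2$ on $(0, \infty) \times \Gamma$, then $c_1 = c_2$, $a_1 = a_2$ and $f_1 = f_2$.
\end{theorem}

\begin{proof}
The flow $\Phi_2^t$ preserves the Liouville measure, which is finite on the unit cosphere bundle of $\Omega$.
Hence $\{\sigma \in \partial_- : \ell_2(\sigma) = \infty\}$ has measure zero; otherwise its forward flow-out would have infinite volume.
For all other $\sigma$, the $g_2$-chord is observed, and Proposition \ref{Chords} gives \eqref{Marker}.
By continuity, \eqref{Marker} holds on all of $\partial_-$.
Every point of $\Omega$ lies on a $g_1$-chord, possibly of infinite length, namely the continuation of a shortest path from $\Gamma$ to that point.
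Lemma \ref{Local-Rigidity} shows that the media are equal.
Lemmas \ref{Exterior} and \ref{Source} then give $f_1 = f_2$.
\end{proof}

\section{Random sources}

It remains to prove Proposition \ref{Random-Sources}.
There are uncountably many graph operators, and we must exclude them all at once.
At frequency $\lambda$ a symmetry imposes about $\lambda^n$ conditions on the noise.
Smoothness, on the other hand, leaves only $e^{C\lambda}$ essentially different operators to be tested.

Put $G = \chi(1 - \Delta)^{-s/2}$.
We realize the noise as $W = \sum X_ke_k$, where $(e_k)$ is a real orthonormal basis of $L^2(\R^n)$ and the $X_k$ are independent standard normal variables.
Since $s > n/2 + 1$, the operator $G$ is Hilbert--Schmidt from $L^2(\R^n)$ to $H_D(\Omega)$.
So $f = f_0 + \sum X_kGe_k$ converges in $H_D(\Omega)$ almost surely.
Below, unlabeled norms are $L^2$ norms or $L^2$ operator norms, and we use the semiclassical calculus of \cite{Zworski} with parameter $1/\lambda$.

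\begin{proof}[Proof of Proposition \ref{Random-Sources}]
We argue in three steps.

\emph{Step 1}: Suppose that $f$ is not asymmetric.
Then there are a graph operator $E$ and an open conic set $\mathcal{V} \subset T^*\Omega \setminus 0$, disjoint from $\WF(Ef - f)$, for which one of the following holds:
\begin{enumerate}
\item[(i)] $F^{-1}\rho_0 \ne \rho_0$ for some $\rho_0 \in \mathcal{V}$;
\item[(ii)] $F^{-1}$ is the identity on $\mathcal{V}$, and the principal symbol $e_0$ of $E$ differs from one at some $\rho_0 \in \mathcal{V}$.
\end{enumerate}
Choose $b \in \ccinf(\mathcal{V})$ supported close to $\rho_0$, with $b(\rho_0) \ne 0$, and set
\[
 R_\lambda = \lambda^s\, b(x, D/\lambda)(E - I).
\]
We regard $R_\lambda$ as an operator on $L^2(\Omega)$.
The wavefront condition gives
\begin{equation}
 \label{Decay}
 \|R_\lambda f\| \to 0 \quad \text{as\ } \lambda \to \infty.
\end{equation}
We claim that for some $L \ge 1$ and all large $\lambda$, the operator $R = R_\lambda$ satisfies
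\begin{equation}
 \label{Norms}
 \|RG\| \le L, \qquad \|RG\|_{\HS}^2 \ge \lambda^n/L.
\end{equation}

The first bound holds because $(E - I)G$ maps $L^2$ to $H^s$, while $b(x, D/\lambda)$ has norm $O(\lambda^{-s})$ from $H^s$ to $L^2$.
For the second, take $b^\prime \in \ccinf(\mathcal{V})$ equal to one near $\supp b$.
In case (i), we choose the supports so small that $b^\prime = 0$ near $F^{-1}(\supp b)$.
Then $b(x, D/\lambda)\,EG\,b^\prime(x, D/\lambda)$ is $O(\lambda^{-\infty})$ in Hilbert--Schmidt norm.
Thus, up to such an error, $R_\lambda G\,b^\prime(x, D/\lambda)$ is in both cases a semiclassical pseudodifferential operator of order zero.
Its principal symbol $q$ is $-b\chi|\xi|^{-s}$ in case (i), and $(e_0 - 1)b\chi|\xi|^{-s}$ in case (ii).
In either case $q(\rho_0) \ne 0$.
The square of its Hilbert--Schmidt norm is $(\lambda/2\pi)^n(\|q\|_{L^2}^2 + o(1))$.
Since $b^\prime(x, D/\lambda)$ is uniformly bounded, \eqref{Norms} follows.

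Next we describe the kernel of $R_\lambda$.
If $\supp b$ is small, then up to an error $O(\lambda^{-\infty})$ we may replace $E$ by an operator with kernel $\int e^{i\varphi(z, y, \theta)}e(z, y, \theta)\,d\theta$.
Here $\varphi$ is real and homogeneous of degree one in $\theta$, and $|\nabla_z\varphi|$ is comparable to $|\theta|$ on the support of the symbol $e$.
The kernel of $b(x, D/\lambda)E$ is then
\[
 (\lambda/2\pi)^n \iiint e^{i\lambda(x - z)\cdot\xi + i\varphi(z, y, \theta)}\, b(x, \xi)\, e(z, y, \theta)\, d\theta\, dz\, d\xi.
\]
Integration by parts in $z$ shows that the regions $|\theta| \le \lambda/C$ and $|\theta| \ge C\lambda$ contribute $O(\lambda^{-\infty})$ when $C$ is large.
In the remaining region we use the variables $\omega = (z, \xi, \theta/\lambda)$, which range over a compact set.
The kernel of $b(x, D/\lambda)$ is already an integral over a compact set.
Hence there is an integer $d$ such that, up to a uniform error $O(\lambda^{-\infty})$, the kernel of $R_\lambda$ is
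\begin{equation}
 \label{Kernel}
 \lambda^d \sum_{i=1}^2 \int_{\R^d} e^{\sqrt{-1}\,\lambda\Psi_i(x, y, \omega)} \alpha_i(x, y, \omega)\, d\omega.
\end{equation}
The real phases $\Psi_i$ and the amplitudes $\alpha_i$ may be taken with support in a fixed compact set, and bounded in every $C^M$ uniformly in $\lambda$.
We have added dummy variables to $\omega$, if necessary, so that one integer $d$ serves as both the dimension and the exponent.

\emph{Step 2}: Fix positive integers $d$ and $L$, and put $M = (d + 2)(2n + d)$.
Let $\mathcal{K}_\lambda(d, L)$ be the class of operators $R$ on $L^2(\Omega)$ that satisfy \eqref{Norms} and whose kernel is uniformly within $1/\lambda$ of a function \eqref{Kernel}, where $\Psi_i$ and $\alpha_i$ are supported in $[-L, L]^{2n+d}$ and have $C^M$ norm at most $L$.
These classes are not random.
By Step 1, if $f$ is not asymmetric, then for some $(d, L)$ and all large integers $\lambda$ there are $R_\lambda \in \mathcal{K}_\lambda(d, L)$ satisfying \eqref{Decay}.

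We use the theorem of Kolmogorov and Tikhomirov \cite{KT}: a bounded subset of $C^M$ on an $N$-dimensional cube can be covered by $\exp(C\varepsilon^{-N/M})$ balls of radius $\varepsilon$ in the uniform norm.
Take $N = 2n + d$ and $\varepsilon = \lambda^{-d-2}$, so that $\varepsilon^{-N/M} = \lambda$.
Changing $\Psi_i$ and $\alpha_i$ by $O(\varepsilon)$ changes \eqref{Kernel} by $O(1/\lambda)$.
It follows that there is a subset $\mathcal{N}_\lambda \subset \mathcal{K}_\lambda(d, L)$, with at most $e^{C\lambda}$ elements, such that every member of $\mathcal{K}_\lambda(d, L)$ is within $C/\lambda$ of $\mathcal{N}_\lambda$ in operator norm.
Here $C$ does not depend on $\lambda$.

\emph{Step 3}: Fix $R \in \mathcal{N}_\lambda$.
Regard $RG$ as a map between real Hilbert spaces, with singular values $s_k$.
By \eqref{Norms}, $s_k \le L$ and $\sum s_k^2 \ge \lambda^n/L$.
If $X$ is standard normal and $m \in \R$, then
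\[
 \mathbb{E}\exp\left( -\frac{(s_kX + m)^2}{2L^2} \right) \le \left( 1 + \frac{s_k^2}{L^2} \right)^{-1/2} \le \exp\left( -\frac{s_k^2}{4L^2} \right).
\]
We expand $Rf = Rf_0 + RGW$ in the singular vectors and multiply these estimates.
Markov's inequality then gives
\[
 \mathbb{P}(\|Rf\| \le 1) \le 2\exp\left( -\frac{\lambda^n}{4L^3} \right).
\]
Let $\mathcal{A}_\lambda$ be the event that $\|Rf\| \le 1$ for some $R \in \mathcal{N}_\lambda$.
Since $n \ge 2$,
\[
 \mathbb{P}(\mathcal{A}_\lambda) \le 2\exp\left( C\lambda - \frac{\lambda^n}{4L^3} \right) \to 0.
\]
So the event that $\mathcal{A}_\lambda$ occurs for all large integers $\lambda$ has probability zero.

If operators $R_\lambda \in \mathcal{K}_\lambda(d, L)$ satisfy \eqref{Decay}, their nearest elements $R_\lambda^\prime \in \mathcal{N}_\lambda$ satisfy
\[
 \|R_\lambda^\prime f\| \le \|R_\lambda f\| + C\lambda^{-1}\|f\| \to 0,
\]
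and then $\mathcal{A}_\lambda$ does occur for all large $\lambda$.
Thus the outcomes for which $f$ is not asymmetric lie in a countable union, over $(d, L)$, of events of probability zero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP}
S.~Acosta and B.~Palacios.
Thermoacoustic tomography for an integro-differential wave equation modeling attenuation.
\emph{J. Differential Equations}, 264:1984--2010, 2018.

\bibitem{CJLLT}
L.~Chen, Y.~Jiang, H.~Liu, C.~W.~K. Lo, and L.~Tao.
Determining evolutionary equations from a single passive boundary observation.
arXiv:2505.08473.

\bibitem{FK}
A.~Feizmohammadi and K.~Krupchyk.
Inverse spectral problems with sparse data and applications to passive imaging on manifolds.
arXiv:2507.22723.

\bibitem{FH}
D.~Finch and K.~S. Hickmann.
Transmission eigenvalues and thermoacoustic tomography.
\emph{Inverse Problems}, 29:104016, 2013.

\bibitem{HLO}
T.~Helin, M.~Lassas, and L.~Oksanen.
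Inverse problem for the wave equation with a white noise source.
\emph{Comm. Math. Phys.}, 332:933--953, 2014.

\bibitem{HLOS}
T.~Helin, M.~Lassas, L.~Oksanen, and T.~Saksala.
Correlation based passive imaging with a white noise source.
\emph{J. Math. Pures Appl.}, 116:132--160, 2018.

\bibitem{Homan}
A.~Homan.
Multi-wave imaging in attenuating media.
\emph{Inverse Probl. Imaging}, 7:1235--1250, 2013.

\bibitem{Hor}
L.~H\"ormander.
\emph{The Analysis of Linear Partial Differential Operators III, IV}.
Springer, 1985.

\bibitem{HAL}
S.~A.~R. Horsley, M.~Artoni, and G.~C. La~Rocca.
Spatial Kramers--Kronig relations and the reflection of waves.
\emph{Nature Photonics}, 9:436--439, 2015.

\bibitem{ISTU}
J.~Ilmavirta, T.~Saksala, A.~Tarikere, and G.~Uhlmann.
Determination of wave speed from point sources.
arXiv:2609.06225.

\bibitem{KL}
Y.~Kian and H.~Liu.
Uniqueness and stability in determining the wave equation from a single passive boundary measurement.
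\emph{Comm. Partial Differential Equations}, 51, 2026. arXiv:2507.10012.

\bibitem{KU}
Y.~Kian and G.~Uhlmann.
Determination of the sound speed and an initial source in photoacoustic tomography.
\emph{Trans. Amer. Math. Soc.}, 378:5329--5353, 2025.

\bibitem{KM}
C.~Knox and A.~Moradifam.
Determining both the source of a wave and its speed in a medium from boundary measurements.
\emph{Inverse Problems}, 36:025002, 2020.

\bibitem{KT}
A.~N. Kolmogorov and V.~M. Tikhomirov.
$\varepsilon$-entropy and $\varepsilon$-capacity of sets in function spaces.
\emph{Uspekhi Mat. Nauk}, 14(2):3--86, 1959.

\bibitem{LU}
H.~Liu and G.~Uhlmann.
Determining both sound speed and internal source in thermo- and photo-acoustic tomography.
\emph{Inverse Problems}, 31:105005, 2015.

\bibitem{Mor}
A.~Moradifam.
Simultaneous recovery of the initial source and sound speed for the wave equation under a constitutive constraint.
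arXiv:2607.19799.

\bibitem{Pal16}
B.~Palacios.
Reconstruction for multi-wave imaging in attenuating media with large damping coefficient.
\emph{Inverse Problems}, 32:125008, 2016.

\bibitem{Pal22}
B.~Palacios.
Photoacoustic tomography in attenuating media with partial data.
\emph{Inverse Probl. Imaging}, 16:1085--1111, 2022.

\bibitem{Stef}
P.~Stefanov.
The identification problem for the attenuated X-ray transform.
\emph{Amer. J. Math.}, 136:1215--1247, 2014.

\bibitem{SU09}
P.~Stefanov and G.~Uhlmann.
Thermoacoustic tomography with variable sound speed.
\emph{Inverse Problems}, 25:075011, 2009.

\bibitem{SU13}
P.~Stefanov and G.~Uhlmann.
Instability of the linearized problem in multiwave tomography of recovery both the source and the speed.
\emph{Inverse Probl. Imaging}, 7:1367--1377, 2013.

\bibitem{SUV}
P.~Stefanov, G.~Uhlmann, and A.~Vasy.
Boundary rigidity with partial data.
\emph{J. Amer. Math. Soc.}, 29:299--332, 2016.

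\bibitem{Tataru}
D.~Tataru.
Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem.
\emph{Comm. Partial Differential Equations}, 20:855--884, 1995.

\bibitem{Taylor}
M.~E. Taylor.
\emph{Pseudodifferential Operators}.
Princeton University Press, 1981.

\bibitem{Vargo}
J.~Vargo.
A proof of lens rigidity in the category of analytic metrics.
\emph{Math. Res. Lett.}, 16:1057--1069, 2009.

\bibitem{Zworski}
M.~Zworski.
\emph{Semiclassical Analysis}.
American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
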